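\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qbar}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title{Singularities of Character Schemes of Oriented\\
Three-Manifolds via Algebraic $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
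We prove that the singularities of $SL_N$-character schemes of closed
oriented three-manifolds, at irreducible algebraic characters, are
exactly those of critical loci defined over number fields. Each of them
occurs, with no smooth factor, for a hyperbolic integral homology
sphere. This holds for every $N\geq2$, and there is a version for every
simply connected simple group. In particular, the underlying reduced
varieties can have any singularity defined over a number field. The
manifolds are obtained by surgery from a class in $K_3$ of the
prescribed local ring.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsubsection*{Character schemes of three-manifolds}

Let $G$ be a split, simply connected, almost simple algebraic group over
$\qq$. The main example is $SL_2$. The \emph{character scheme} of a
closed connected three-manifold $M$ is the affine quotient
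$$X_G(M)=\Hom(\pi_1M,G)/\!\!/G\,.$$
A representation is called \emph{good} if its image lies in no proper
parabolic subgroup and its centralizer is the centre of $G$, both over
an algebraically closed field. Zariski dense representations are good,
and for $SL_N$ good means absolutely irreducible. At a good
representation, passing to the quotient creates no singularities, so any
singularity of $X_G(M)$ is due to the relations in $\pi_1M$. We ask
which singularities occur.

Kapovich and Millson \cite{KM} proved Murphy's law, in the sense of
\cite{Vakil}, for $SL_2$-representation schemes of closed three-manifold
groups: up to a smooth factor, every germ of a scheme over $\qq$ at a
rational point appears. Their construction produces non-orientable
manifolds.

For oriented $M$ the answer has to be different. Poincar\'e duality
makes the obstruction space $H^2(M,\g)$ dual to the tangent space
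$H^1(M,\g)$, and the good locus has a \emph{symmetric obstruction
theory} in the sense of Behrend \cite{Beh}. As noted there, this rules
out singular reduced local complete intersections. More is true. By
\cite{PTVV} and \cite{BBJ}, the good locus is locally the
scheme-theoretic critical locus $\Crit(f)$ of a function $f$ on a smooth
variety. This local structure underlies the $SL_2(\mathbb C)$ Floer
cohomology of Abouzaid and Manolescu \cite{AM}.

The problem that remains in the oriented case is whether there are
further restrictions, either in general or for special classes such as
homology spheres and hyperbolic manifolds.

\subsubsection*{Critical loci}

We will show that there are none. Let $f$ be a regular function on a
smooth variety over a number field $F$, and let $P$ be a rational point
of $\Crit(f)$. We construct a hyperbolic integral homology sphere $M$
and a Zariski dense representation $\pi_1M\to G(F)$, with character
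$\chi$, such that
\begin{equation}\label{main}
\OO_{X_G(M)_F,\,\chi}\cong\OO_{\Crit(f),\,P}\,.
\end{equation}
This is an isomorphism of Zariski local rings. No smooth factor is
added, and the critical point need not be isolated. The formal statement
is Theorem~\ref{realize}. It has the following consequences, for each
fixed $G$.

\smallskip\noindent$\bullet$
The complete local rings of character schemes of closed oriented
three-manifolds at good algebraic points are precisely those of critical
loci over $\qbar$ (Theorem~\ref{classify}). At isolated points they are
precisely the Milnor algebras over $\qbar$.

\smallskip\noindent$\bullet$
The \emph{reduced} character varieties of hyperbolic homology spheres
satisfy Murphy's law in a strict form. Every point of every variety over
$\qbar$ has a Zariski neighbourhood which is open in one of them
(Corollary~\ref{reduced}).

\smallskip\noindent$\bullet$
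The Behrend function of these schemes takes every non-zero integer
value (Corollary~\ref{weights}).

\subsubsection*{Algebraic $K$-theory}

Let $R$ be the ring on the right of (\ref{main}). It is known that a
ring can often be recovered from the deformations of a Chevalley group
over it. Rapinchuk \cite{Rap} used this to prescribe character varieties
of finitely generated groups, and Dorobisz \cite{Dor} and Eardley and
Manoharmayum \cite{EM} used it to prescribe universal deformation rings
of profinite groups. We borrow this idea to obtain a finitely generated
group $\Gamma\subset G(R)$ with the correct first order deformations.

If $\pi_1M$ maps onto $\Gamma$, then $\Spec R$ embeds in the germ of
$X_G(M)$. Dehn surgery on $M$ will make the tangent spaces agree. The
difficulty is that $\pi_1M$ may have too few relations to impose all the
equations of $R$. We will see that the image of the fundamental class
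$$[M]\longmapsto z\in H_3\big(G(R),\zz\big)$$
controls this. The class $z$ pairs the equations of $R$ with its tangent
vectors, and any equation detected by the pairing is imposed by
$\pi_1M$. Our surgeries do not change $z$.

So we need a class $z$ which detects every equation. This is where $f$
enters. The identity $df=\sum f_i\,dt_i$ defines a class in the cyclic
homology group $HC_2(R)$. The cdh descent theorem of Corti\~nas,
Haesemeyer, Schlichting and Weibel \cite{CHSW} turns it into an element
of $K_3(R)$, and the stability theorem of Nesterenko and Suslin
\cite{NS} lets us pass from there to the third homology of $SL_2(R)$.

We do not know whether the analogous statement holds for compact groups
and real critical loci.

\subsubsection*{Conventions}

Throughout, $F$ is a number field and $(R,\m)$ is a local $F$-algebra,
essentially of finite type, with residue field $F$. A bar denotes
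reduction modulo $\m$. Derivations vanish on $F$, so differentials over
$\qq$ and over $F$ agree. The tangent space of $R$ is $\Der(R,F)$.

We write $\g$ for the Lie algebra of $G$ over $F$. A group mapping to
$G(R)$ acts on $\g$ through $G(F)$ and the adjoint representation. Fix a
split maximal torus $T$, with Lie algebra $\mathfrak t\subset\g$, and a
system of simple roots. Each simple root $\alpha$ gives an embedding
$\iota_\alpha:SL_2\to G$. The images of
$$\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\r&1\end{pmatrix},\qquad
\begin{pmatrix}v&0\\0&v^{-1}\end{pmatrix}$$
are denoted $x_\alpha(r)$, $x_{-\alpha}(r)$ and $h_\alpha(v)$. We single
out one of these embeddings and call it $\iota$. The invariant form
$(\ ,\ )$ on $\g$ is scaled so that its pullback under $\iota$ is the
trace form.

Hochschild, cyclic and negative cyclic homology, $HH$, $HC$ and $HN$,
are taken over $\qq$. Our reference for them is \cite{Loday}.

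\section{Obstructions and third homology}

\subsection{A cohomology class of degree three}

A \emph{small extension} of $R$ is a surjection of local $F$-algebras
$R'\to R$ whose kernel is a one-dimensional vector space $F\epsilon$. It
is \emph{split} if it has a section which is a homomorphism of algebras.
In that case $\epsilon$ does not lie in the square of the maximal ideal
of $R'$.

Any small extension has an $F$-linear section $s$ with $s(1)=1$. The
formula
$$s(a)s(b)=s(ab)+\varphi(a,b)\,\epsilon$$
defines a symmetric Hochschild 2-cocycle $\varphi:R\times R\to F$ with
$\varphi(1,\,\cdot\,)=0$.

Let $H$ be a linear algebraic group over $F$ with Lie algebra
$\mathfrak h$. As $H$ is smooth, we have an extension of groups
$$1\longrightarrow\mathfrak h\longrightarrow H(R')\longrightarrow H(R)
\longrightarrow1\,.$$
Let $o_{R'}\in H^2(H(R),\mathfrak h)$ be its class. A tangent vector
$\delta\in\Der(R,F)$ defines a homomorphism $a\mapsto\bar
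a+\delta(a)\epsilon$ from $R$ to the dual numbers $F[\epsilon]$. The
induced map $H(R)\to H(F[\epsilon])$ has the form $g\mapsto(1+\epsilon
u_\delta(g))\bar g$, where $u_\delta$ is a 1-cocycle with values in
$\mathfrak h$. Given an invariant symmetric bilinear form $q$ on
$\mathfrak h$, put
$$c_q(R',\delta)=q(o_{R'}\cup u_\delta)\in H^3\big(H(R),F\big)\,.$$
We omit $q$ when it is the trace form of $GL_N$ or $SL_2$, or the chosen
form on $\g$.

\begin{lem}\label{basic}
These classes have the following properties.

(i) They are linear in $q$, and $p^\ast c_q=c_{p^\ast q}$ for every
homomorphism $p$ of algebraic groups.

(ii) They vanish if $H$ is a split torus.

(iii) For $H=GL_N$, the class $c(R',\delta)$ is represented by the
cocycle
\begin{equation}\label{cocycle}
(g_1,g_2,g_3)\longmapsto
\tr\big((\bar g_1\bar g_2\bar g_3)^{-1}\,\varphi(g_1,g_2)\,
\delta(g_3)\big)\,.
\end{equation}
Here $\varphi(g,h)_{ik}=\sum_j\varphi(g_{ij},h_{jk})$, and $\delta$ is
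applied entry by entry.
\end{lem}
\begin{proof}
Both $o_{R'}$ and $u_\delta$ are natural in $H$, which gives (i). For a
torus, $H(R')$ is an abelian group and its subgroup $\mathfrak h$ is
divisible. The extension therefore splits, which gives (ii).

For (iii), apply $s$ entry by entry to get a set-theoretic section of
$GL_N(R')\to GL_N(R)$. The resulting 2-cocycle is
$\varphi(g_1,g_2)(\bar g_1\bar g_2)^{-1}$. Moreover
$u_\delta(g_3)=\delta(g_3)\bar g_3^{-1}$. To form the cup product, we
conjugate the second matrix by $\bar g_1\bar g_2$, multiply on the left
by the first, and take the trace. The result is (\ref{cocycle}).
\end{proof}

\begin{defn}
A class $z\in H_3(G(R),\zz)$ is {\bf non-degenerate} if, for every
non-split small extension $R'$ of $R$, there is a $\delta\in\Der(R,F)$
such that $\langle c(R',\delta),z\rangle\neq0$.
\end{defn}

\subsection{Recognizing the local ring}

Let $\pi$ be a finitely generated group, and let $X=\Hom(\pi,G)/\!\!/G$,
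considered over $F$. Let $\rho:\pi\to G(R)$ be a homomorphism whose
reduction $\bar\rho$ is Zariski dense. Denote by $\chi\in X(F)$ the
character of $\bar\rho$, and put $S=\OO_{X,\chi}$. Then $\rho$ defines a
local homomorphism $S\to R$.

We use a standard consequence of Luna's slice theorem \cite{Luna} (see
also \cite{Sik}). Near the character of a good representation, the map
$\Hom(\pi,G)\to X$ is a torsor under the adjoint group of $G$. In
particular it is smooth at $\bar\rho$, and $\Der(S,F)=H^1(\pi,\g)$. The
tangent map of $S\to R$ sends $\delta$ to $\rho^\ast u_\delta$.

\begin{prop}\label{criterion}
Assume that

(i) $S\to R$ is surjective,

(ii) every class in $H^1(\pi,\g)$ has the form $\rho^\ast u_\delta$,

(iii) the image of $H_3(\pi,\zz)\to H_3(G(R),\zz)$ contains a
non-degenerate class.

\noindent Then $S\to R$ is an isomorphism.
\end{prop}
\begin{proof}
Let $I$ be the kernel. By (ii), every derivation $S\to F$ vanishes on
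$I$, so $I\subset\m_S^2$. Suppose that $I\neq0$. By Nakayama's lemma
there is an ideal $I'$ with $\m_SI\subset I'\subset I$ and
$\dim_FI/I'=1$. Then $R'=S/I'$ is a small extension of $R$. It is not
split, because its kernel lies in the square of the maximal ideal.

By construction, the map $\Spec R\to X$ extends to $\Spec R'$. Since
$\Hom(\pi,G)\to X$ is smooth at $\bar\rho$, the representation $\rho$
lifts to $G(R')$. Hence $\rho^\ast o_{R'}=0$, and so $\rho^\ast
c(R',\delta)=0$ for all $\delta$. This contradicts (iii).
\end{proof}

\section{The homology class of a critical locus}

Let $A$ be the local ring of a smooth $F$-variety at a rational point,
with regular parameters $t_1,\ldots,t_n$. Let $f\in A$, write
$df=\sum_if_i\,dt_i$, and assume that all $f_i$ vanish at the point. In
this section
$$R=A/(f_1,\ldots,f_n)\,.$$
Our aim is to construct a non-degenerate class in $H_3(G(R),\zz)$.

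\subsection{Pairing extensions with tangent vectors}

Let $R'$ be a small extension of $R$, with $s$ and $\varphi$ as above.
We regard $s$, $\varphi$ and tangent vectors $\delta$ as defined on $A$,
through the projection to $R$. Since $A$ is formally smooth, this
projection lifts to a homomorphism $A\to R'$. Write the lift as
$a\mapsto s(a)+\ell(a)\epsilon$, where $\ell:A\to F$ is linear. It is
multiplicative, so
\begin{equation}\label{ell}
\varphi(a,b)=\ell(ab)-\bar a\,\ell(b)-\bar b\,\ell(a)\,.
\end{equation}
Define
$$\beta(R',\delta)=\sum_{i=1}^n\ell(f_i)\,\delta(t_i)\,.$$
This is the pairing between obstructions and tangent vectors given by
the symmetric obstruction theory of a critical locus
\cite[Section~3]{Beh}. We need only the following property.

\begin{lem}\label{hessian}
The number $\beta(R',\delta)$ does not depend on the lift. If it
vanishes for all $\delta$, then $R'$ is split.
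\end{lem}
\begin{proof}
Let $Q$ be the Hessian matrix of $f$ at the closed point. The vectors
$(\delta(t_i))_i$, for $\delta\in\Der(R,F)$, form the kernel of $Q$.
The lifts $A\to R'$ form a torsor under $\Der(A,F)$, and changing the
lift adds an arbitrary element of the image of $Q$ to the vector
$(\ell(f_i))_i$. As $Q$ is symmetric, its image is the orthogonal
complement of its kernel. This proves the first claim. It also shows
that, if $\beta(R',\,\cdot\,)=0$, some lift sends every $f_i$ to zero.
That lift factors through $R$ and splits $R'$.
\end{proof}

\subsection{A cyclic cycle}

The cup product of $\varphi$ and $\delta$ is a normalized Hochschild
3-cocycle with values in $F$. It defines a linear map
$$\Phi:HH_3(R)\longrightarrow F\,,\qquad
a_0\otimes a_1\otimes a_2\otimes a_3\longmapsto
\bar a_0\,\varphi(a_1,a_2)\,\delta(a_3)\,.$$

Recall the Hodge decomposition for commutative $\qq$-algebras
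\cite[4.5, 4.6]{Loday}. We have $HC_2=HC_2^{(1)}\oplus HC_2^{(2)}$, and
Connes' operator $B$ factors as
$$HC_2^{(i)}\longrightarrow HN_3^{(i+1)}\longrightarrow
HH_3^{(i+1)}\,.$$
The summand $HH_3^{(3)}\cong\Omega^3$ is represented by chains which are
antisymmetric in their last three factors.

\begin{lem}\label{cyclic}
There is a class $\zeta\in HC_2^{(1)}(R)$ such that
$\Phi(B\zeta)=\beta(R',\delta)$ for all $R'$ and $\delta$.
\end{lem}
\begin{proof}
We compute in Connes' complex. For the ring $A$, its term of degree one
is $\bigwedge^2_\qq A$, and the boundary of $a\otimes b\otimes c$ is
$$ab\wedge c+bc\wedge a+ca\wedge b\,.$$
The quotient by these boundaries is $HC_1(A)=\Omega^1_A/dA$, where
$a\wedge b$ corresponds to $a\,db$. Since $\sum f_i\,dt_i$ is exact,
there are finitely many triples $(a_\nu,b_\nu,c_\nu)$ in $A$ with
\begin{equation}\label{boundary}
\sum_if_i\wedge t_i=\sum_\nu\big(a_\nu b_\nu\wedge c_\nu+
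b_\nu c_\nu\wedge a_\nu+c_\nu a_\nu\wedge b_\nu\big)\,.
\end{equation}
The left side maps to zero in $\bigwedge^2_\qq R$. Thus $\sum_\nu
a_\nu\otimes b_\nu\otimes c_\nu$ defines a class $\zeta'\in HC_2(R)$.

In the normalized Hochschild complex, $B(a\otimes b\otimes c)$ is the
sum of $1\otimes a\otimes b\otimes c$ over the cyclic permutations of
$(a,b,c)$. By (\ref{ell}) and the Leibniz rule,
$$\Phi\big(B(a\otimes b\otimes c)\big)
=\sum_{\rm cyclic}\varphi(a,b)\,\delta(c)
=\sum_{\rm cyclic}\big(\ell(ab)\,\delta(c)-\ell(c)\,\delta(ab)\big)\,.$$
So $\Phi(B\zeta')$ is the value of the alternating form
$\ell\wedge\delta$ on the right side of (\ref{boundary}). Evaluating on
the left side instead, and using $\delta(f_i)=0$, we get
$\Phi(B\zeta')=\beta(R',\delta)$.

Finally, $\Phi$ vanishes on $HH_3^{(3)}(R)$, because $\varphi$ is
symmetric. We may therefore take for $\zeta$ the component of $\zeta'$
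in $HC_2^{(1)}(R)$.
\end{proof}

\subsection{Lifting to $K$-theory}

The \emph{Dennis trace} $K_3(R)\to HH_3(R)$ is the Hurewicz map
$K_3(R)\to H_3(GL(R),\zz)$, followed by the map given on the bar complex
by
\begin{equation}\label{dennis}
[g_1|g_2|g_3]\longmapsto\sum_{i,j,k,l}
\big((g_1g_2g_3)^{-1}\big)_{ij}\otimes(g_1)_{jk}\otimes(g_2)_{kl}
\otimes(g_3)_{li}\,.
\end{equation}
It equals the composition of the Jones--Goodwillie Chern character
$K_3(R)\to HN_3(R)$ with the projection $HN_3(R)\to HH_3(R)$; see
\cite[8.4, 11.4]{Loday}. The following result, which builds on
\cite{Cor}, is Theorem~4.6 of \cite{CHSW}.

\begin{thm}[Corti\~nas, Haesemeyer, Schlichting, Weibel]\label{descent}
On schemes of finite type over a field of characteristic zero, the
homotopy fibre $K^{\rm inf}$ of the Chern character $K\to HN$ satisfies
cdh descent. That is, $K^{\rm inf}(Y)\to\mathbb H_{\rm cdh}(Y,K^{\rm
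inf})$ is a weak equivalence for every such scheme $Y$.
\end{thm}

\begin{lem}\label{lift}
For every commutative $\qq$-algebra $C$ and every $\zeta\in
HC_2^{(1)}(C)$, the class $B\zeta\in HH_3(C)$ is the Dennis trace of an
element of $K_3(C)$.
\end{lem}
\begin{proof}
The class $\zeta$ comes from a finitely generated subalgebra. By
naturality we may assume that $Y=\Spec C$ is of finite type over $\qq$.
Let $\eta\in HN_3^{(2)}(C)$ be the image of $\zeta$. In view of the
exact sequence
$$K_3(C)\longrightarrow HN_3(C)\stackrel{\partial}{\longrightarrow}
K_2^{\rm inf}(C)\,,$$
it suffices to show that $\partial\eta=0$. By Theorem~\ref{descent}, the
map $\partial$ factors through $\pi_3\mathbb H_{\rm cdh}(Y,HN)$. The
Hodge decomposition is natural on the level of complexes, so the image
of $\eta$ in this group comes from $\pi_3\mathbb H_{\rm
cdh}(Y,HN^{(2)})$.

On a smooth affine $\qq$-scheme we have
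$HN_j^{(2)}=H^{4-j}(\Omega^{\geq2})$, where $\Omega^{\geq2}$ is the part
of the de Rham complex in degrees at least two. This group vanishes for
$j\geq3$. By resolution of singularities, every scheme of finite type
over $\qq$ has a cdh cover by smooth affine schemes. Hence the cdh sheaf
associated with $HN_j^{(2)}$ is zero for all $j\geq3$. The descent
spectral sequence now gives $\pi_3\mathbb H_{\rm cdh}(Y,HN^{(2)})=0$.
\end{proof}

\subsection{Reduction to $SL_2$}

We need the degree three case of the main theorem of \cite{NS}.

\begin{thm}[Nesterenko, Suslin]\label{stability}
For a local ring $R$ with infinite residue field, the map
$H_3(GL_3(R),\zz)\to H_3(GL(R),\zz)$ is an isomorphism. The homology
product on the diagonal subgroup induces an isomorphism from the Milnor
group $K_3^M(R)$ to the cokernel of $H_3(GL_2(R),\zz)\to
H_3(GL_3(R),\zz)$.
\end{thm}

\begin{prop}\label{class}
There is a class $z\in H_3(SL_2(R),\zz)$ such that $\iota_\ast z\in
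H_3(G(R),\zz)$ is non-degenerate.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lift} to the class $\zeta$ of Lemma~\ref{cyclic}, and
take the Hurewicz image of the resulting element of $K_3(R)$. By
Theorem~\ref{stability} it comes from a class $z_3\in
H_3(GL_3(R),\zz)$. The composition of (\ref{dennis}) with $\Phi$ is the
cocycle (\ref{cocycle}), so
$$\langle c(R',\delta),z_3\rangle=\beta(R',\delta)
\qquad\text{for all $R'$ and $\delta$.}$$
Again by Theorem~\ref{stability}, $z_3$ is the sum of the image of a
class $z_2\in H_3(GL_2(R),\zz)$ and a class coming from the diagonal
torus. The second summand pairs to zero with $c(R',\delta)$, by
Lemma~\ref{basic}~(ii). So the same formula holds for $z_2$.

On $\mathfrak{gl}_2$ we have $\tr(XY)=\tr(X_0Y_0)+\frac12\tr X\tr Y$,
where $X_0$ and $Y_0$ are the trace-free parts. The first term is pulled
back from $PGL_2$. The second is pulled back from $\mathbb G_m$ by the
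determinant, and so contributes nothing to $c(R',\delta)$. Thus
$\langle c(R',\delta),z_2\rangle$ depends only on the image of $z_2$ in
$H_3(PGL_2(R),\qq)$.

The homomorphism $SL_2(R)\to PGL_2(R)$ has kernel $\{\pm1\}$. Its image
is normal, with quotient $R^\times/(R^\times)^2$. Both groups are
locally finite, so they have no higher homology with coefficients in a
$\qq$-vector space. By the Hochschild--Serre spectral sequence,
$H_3(SL_2(R),\qq)\to H_3(PGL_2(R),\qq)$ is surjective. Clearing
denominators, we obtain $z\in H_3(SL_2(R),\zz)$ and an integer $N>0$
such that
$$\langle c(R',\delta),z\rangle=N\beta(R',\delta)
\qquad\text{for all $R'$ and $\delta$.}$$
By Lemma~\ref{basic}~(i) the same holds for $\iota_\ast z$, which is
therefore non-degenerate by Lemma~\ref{hessian}.
\end{proof}

\begin{ex}
For $f=t_1t_2t_3$ such a class can be written down. Here $R$ is the
local ring of the three coordinate axes at the origin. Choose a basis
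$N_1,N_2,N_3$ of $\mathfrak{sl}_2$ consisting of nilpotent matrices. The
elements $1+t_iN_i$ of $SL_2(R)$ commute, so they define a map from the
three-torus to the classifying space of $SL_2(R)$. By (\ref{cocycle})
and (\ref{ell}), the value of $c(R',\delta)$ on this torus is
$\tr([N_1,N_2]N_3)\,\beta(R',\delta)$, and the first factor is not zero.
\end{ex}

\section{Elementary subgroups}

In this section $R$ need not be the local ring of a critical locus. We
construct subgroups of $G(R)$ which satisfy the first two hypotheses of
Proposition~\ref{criterion}. Compare \cite{Rap}, \cite{Dor} and
\cite{EM}. We give a direct argument, which also covers rank one.

\subsection{The group $\Gamma$}

Choose a finite set $\Sigma\subset R$, containing $2$, such that $v$ and
$1+v$ are units for all $v\in\Sigma$. Let $W\subset R^\times$ be the
group generated by these units, and let $R_0$ be the additive span of
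the squares of the elements of $W$.

Then $R_0$ is a ring. It contains $\frac14$, and hence $\frac12$. The
identities $2v=(1+v)^2-v^2-1$ and $w^{-1}=w\cdot w^{-2}$ show that it
contains $W$. In particular $3$ is invertible in $R_0$, and $W$ spans
$R_0$ additively.

Every element of $R$ differs by an integer from an element $v$ for which
$v$ and $1+v$ are units. So by enlarging $\Sigma$ we can make $R_0$
contain any given finite subset of $R$. As $R$ is a localization of a
finitely generated ring, we may and will assume that $R$ is the
localization of $R_0$ at $R_0\cap\m$.

\begin{defn}
Let $\Gamma\subset G(R)$ be the subgroup generated by the elements
$x_{\pm\alpha}(r)$, for simple roots $\alpha$ and $r\in R_0$.
\end{defn}

For $v\in W$, put
$w_\alpha(v)=x_\alpha(v)\,x_{-\alpha}(-v^{-1})\,x_\alpha(v)$. This is an
element of order four in $\Gamma$, and
$h_\alpha(v)=w_\alpha(v)w_\alpha(1)^{-1}$ lies in $\Gamma$ as well.

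\begin{lem}\label{gamma}
(i) The group $\Gamma$ is finitely generated and perfect, and its image
in $G(F)$ is Zariski dense.

(ii) The $\qq$-span of the traces of the elements of $\Gamma$ in the
adjoint representation contains $R_0$.

(iii) Given $z\in H_3(SL_2(R),\zz)$, we can choose $\Sigma$ so that
$\iota_\ast z$ comes from $H_3(\Gamma,\zz)$.
\end{lem}
\begin{proof}
Conjugation by $h_\alpha(v)$ sends $x_{\pm\alpha}(r)$ to
$x_{\pm\alpha}(v^{\pm2}r)$. Hence $\Gamma$ is generated by the elements
$x_{\pm\alpha}(1)$ and $h_\alpha(v)$, where $v$ runs through generators
of $W$. Taking $v=2^{\pm1}$ shows that $x_{\pm\alpha}(3r)$ is a
commutator, so $\Gamma$ is perfect. The subgroups
$\iota_\alpha(SL_2(\zz))$ of $\Gamma$ already generate a Zariski dense
subgroup of $G$. This proves (i).

Let $e_{\pm\alpha}$ be the root vectors defining $x_{\pm\alpha}$. The
trace of $\Ad(x_\alpha(r)x_{-\alpha}(1))$ is $p(r)$, for a polynomial
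$p$ with rational coefficients. The linear coefficient of $p$ is the
value of the Killing form on $e_\alpha$ and $e_{-\alpha}$, which is not
zero. By Vandermonde's determinant, $r$ is a rational linear combination
of the elements $p(jr)$, for $0\leq j\leq\deg p$. This proves (ii).

A cycle representing $z$ involves only finitely many matrices. Since $R$
is local, each of them is a product of elementary matrices. For (iii),
choose $\Sigma$ so that $R_0$ contains the entries of all these factors.
\end{proof}

\subsection{First order deformations}

\begin{prop}\label{rigid}
Every class in $H^1(\Gamma,\g)$ has the form $u_\delta$, for some
$\delta\in\Der(R,F)$.
\end{prop}
\begin{proof}
A cocycle is the same thing as a homomorphism $\sigma:\Gamma\to
G(F[\epsilon])$ lifting the reduction $\Gamma\to G(F)$. Adding a
coboundary amounts to conjugating $\sigma$ by an element of
$1+\epsilon\g$. We have to show that, after such a conjugation, $\sigma$
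is induced by a ring homomorphism $R\to F[\epsilon]$.

Let $D\subset\Gamma$ be generated by the elements $h_\alpha(2)$. It is
Zariski dense in $T$, so the roots restrict to distinct non-trivial
characters of $D$. An abelian group has no cohomology with coefficients
in a non-trivial character. Hence $H^1(D,\g)=H^1(D,\mathfrak t)$, and we
may assume that $\sigma(D)\subset T(F[\epsilon])$.

Let $\gamma$ be a simple root or the negative of one. For $r\in R_0$,
the element $\sigma(x_\gamma(r))$ is unipotent, so it has a logarithm
$Y(r)\in\g\otimes F[\epsilon]$. The map $Y$ is additive, hence
$\zz[\frac12]$-linear. For $d\in D$ the number $\gamma(d)$ is a power of
$2$, and therefore
$$\Ad(\sigma(d))\,Y(r)=\gamma(d)\,Y(r)\,.$$
The operator $\Ad(\sigma(d))-\gamma(d)$ preserves the weight spaces of
$T$. On each weight space other than that of $\gamma$, it is invertible
for some $d$. So $Y(r)$ has weight $\gamma$, and
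$$\sigma(x_\gamma(r))=x_\gamma(\tau_\gamma(r))$$
for an additive map $\tau_\gamma:R_0\to F[\epsilon]$ lifting
$r\mapsto\bar r$. Conjugating by an element of $1+\epsilon\mathfrak t$,
we arrange that $\tau_\alpha(1)=1$ for all simple roots $\alpha$.

Fix a simple root $\alpha$ and $v\in W$. Then $\sigma(w_\alpha(v))$ is
the image under $\iota_\alpha$ of a matrix $g\in SL_2(F[\epsilon])$ with
trace
$$\theta=2-2\,\tau_\alpha(v)\,\tau_{-\alpha}(v^{-1})\in F\epsilon\,.$$
The Cayley--Hamilton theorem gives $g^4=1-2\theta g$. As $g^4=1$, we
find $\theta=0$, that is,
$\tau_{-\alpha}(v^{-1})=\tau_\alpha(v)^{-1}$. It follows that
$$\sigma(w_\alpha(v))=w_\alpha(\tau_\alpha(v))\,,\qquad
\sigma(h_\alpha(v))=h_\alpha(\tau_\alpha(v))\,.$$
Thus $\tau_\alpha$ is multiplicative on $W$, and agrees there with
$\tau_{-\alpha}$. Since $W$ spans $R_0$, the maps $\tau_\alpha$ and
$\tau_{-\alpha}$ are equal and are ring homomorphisms.

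Now let $\alpha$ and $\alpha'$ be adjacent in the Dynkin diagram. There
is an integer $k\neq0$ such that
$h_\alpha(v)\,x_{\alpha'}(1)\,h_\alpha(v)^{-1}=x_{\alpha'}(v^k)$.
Applying $\sigma$ gives $\tau_\alpha(v)^k=\tau_{\alpha'}(v)^k$. The
group $1+F\epsilon$ has no torsion, so $\tau_\alpha=\tau_{\alpha'}$. The
Dynkin diagram is connected, so all the $\tau_\gamma$ are one ring
homomorphism $\tau:R_0\to F[\epsilon]$. It extends to the localization
$R$, and it induces $\sigma$, because it does so on generators.
\end{proof}

\section{Surgery}

Fix a group $\Gamma$ as in the previous section and a class $z\in
H_3(\Gamma,\zz)$.

\begin{defn}
A {\bf model} for $z$ is a closed connected oriented three-manifold $M$,
together with a surjection $\rho:\pi_1M\to\Gamma$ such that
$\rho_\ast[M]=z$.
\end{defn}

Let $K\subset M$ be a knot whose homotopy class lies in $\ker\rho$, and
let $E$ be its exterior. Then \emph{every Dehn filling of $E$ is again a
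model for $z$}. Indeed, $\pi_1E\to\Gamma$ is surjective. The classifying
map $M\to B\Gamma$ can be chosen constant on a tubular neighbourhood of
$K$. Its restriction to $E$ extends over the new solid torus as a
constant map, and the image of the fundamental class is unchanged. The
same applies to links whose components all lie in $\ker\rho$.

\subsection{Homology spheres}

\begin{lem}\label{sphere}
The class $z$ has a model which is an integral homology sphere.
\end{lem}
\begin{proof}
Every integral homology class of degree three is represented by a map
from a closed oriented three-manifold. Forming the connected sum of its
components, and of finitely many copies of $S^1\times S^2$ mapping to
generators of $\Gamma$, we obtain a model $M$. Since $\Gamma$ is
perfect, in any model every class in $H_1(M,\zz)$ is represented by a
knot in $\ker\rho$.

If $b_1(M)>0$, choose such a knot $K$ of infinite order in homology. Some
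closed surface has non-zero intersection number with $K$, so the
meridian vanishes in $H_1(E,\qq)$. Thus $H_1(E,\qq)=H_1(M,\qq)$, and an
integral surgery on $K$ lowers $b_1$. We may therefore assume that $M$
is a rational homology sphere.

A framed oriented link in $M$ now has a rational linking matrix
$\Lambda$. Modulo integers, $\Lambda$ depends only on the homology
classes of the components. The first homology of the manifold obtained
by surgery has order $|\det\Lambda|\cdot|H_1(M,\zz)|$, where order zero
means infinite. By the Lickorish--Wallace theorem, there is a framed
link $L\subset M$ on which surgery yields $S^3$. Choose a framed link
$L'$ whose components lie in $\ker\rho$ and are homologous to those of
$L$. The two linking matrices differ by an integral symmetric matrix. We
make them equal by changing the framings of $L'$ and by passing its
components through one another. This does not affect their homotopy
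classes. Surgery on $L'$ then gives a model with trivial first homology.
\end{proof}

\subsection{Removing tangent vectors}

Let $M$ be a model and $u:\pi_1M\to\g$ a cocycle. The restriction of $u$
to $\ker\rho$ is a $\pi_1M$-equivariant homomorphism, and it depends
only on the cohomology class of $u$. It vanishes if and only if $u$ is
pulled back from $\Gamma$.

\begin{lem}\label{surgery}
Let $M$ be a model which is an integral homology sphere, and let
$\kappa\in\ker\rho$. There is a model $M'$ which is a hyperbolic
integral homology sphere and satisfies
$$\dim H^1(M',\g)\leq\dim H^1(M,\g)\,.$$
The inequality can be made strict if there is a cocycle $u$ on $\pi_1M$
with $\big(u(\kappa),u(\kappa)\big)\neq0$.
\end{lem}
\begin{proof}
By Myers \cite{Myers} and Thurston's hyperbolization theorem, every free
homotopy class of loops in a closed oriented three-manifold contains a
knot with hyperbolic complement. Choose such a knot in the class of
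$\kappa$. Let $E$ be its exterior, $\mu$ its meridian and $\lambda$ its
Seifert longitude, based so that $\lambda$ maps to $\kappa$ in $\pi_1M$.
For $j\in\zz$, let $M_j$ be the filling of $E$ along $\mu\lambda^j$.
Then $M_0=M$, and every $M_j$ is a model and an integral homology sphere.
By the hyperbolic Dehn surgery theorem \cite{Thurston}, all but finitely
many $M_j$ are hyperbolic.

Put $V=H^1(E,\g)$. The elements $\mu$ and $\lambda$ act trivially on
$\g$, so evaluation on them defines linear maps $a,b:V\to\g$. A cocycle
on $\pi_1E$ descends to $\pi_1M_j$ if and only if it vanishes on
$\mu\lambda^j$. Thus
$$H^1(M_j,\g)=\ker(a+jb)\,.$$
For $v,v'\in V$, the scalar cup product of $v$ and $v'$ vanishes on the
torus $\partial E$, which is a boundary in $E$. This says that
\begin{equation}\label{isotropic}
(av,bv')=(bv,av')\,.
\end{equation}

Let $k$ be the rank of $a+tb$ over the field $F(t)$. Then $k$ is at
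least the rank of $a$, and $a+jb$ has rank $k$ for all but finitely many
$j$. Take $M'=M_j$ for large $j$. This gives the required inequality.

Suppose that equality holds, so that $k$ is the rank of $a$. Over
$F[[t]]$, all non-zero elementary divisors of $a+tb$ are then units.
Hence every $u\in\ker a=H^1(M,\g)$ extends to a series $u+tu_1+\cdots$
in the kernel of $a+tb$. Comparing coefficients of $t$ gives $bu=-au_1$.
By (\ref{isotropic}),
$$\big(u(\kappa),u(\kappa)\big)=(bu,bu)=-(au_1,bu)=-(bu_1,au)=0\,.$$
This proves the last assertion.
\end{proof}

\begin{prop}\label{model}
The class $z$ has a model $M$ which is a hyperbolic integral homology
sphere, and for which $\rho^\ast:H^1(\Gamma,\g)\to H^1(M,\g)$ is
surjective.
\end{prop}
\begin{proof}
By Lemma~\ref{sphere}, there are models which are integral homology
spheres. Choose one for which $\dim H^1(M,\g)$ is minimal. By
Lemma~\ref{surgery}, applied with $\kappa=1$, we can take it to be
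hyperbolic.

Let $u$ be a cocycle on $\pi_1M$. By minimality and
Lemma~\ref{surgery}, every element of the additive group $u(\ker\rho)$
is isotropic. By polarization, the $F$-span of this group is a totally
isotropic subspace of $\g$, so it is a proper subspace. It is invariant
under $\Gamma$. But $\Gamma$ acts irreducibly on $\g$, because its image
in $G(F)$ is Zariski dense. So $u$ vanishes on $\ker\rho$.
\end{proof}

\subsection{Conclusions}

\subsubsection*{Every critical locus occurs}

\begin{thm}\label{realize}
Let $G$ be a split, simply connected, almost simple group over $\qq$.
Let $f$ be a regular function on a smooth variety over a number field
$F$, and let $P$ be an $F$-rational point of $\Crit(f)$. Then there are
a closed hyperbolic integral homology three-sphere $M$ and a Zariski
dense representation $\pi_1M\to G(F)$, with character $\chi$, such that
$$\OO_{X_G(M)_F,\,\chi}\cong\OO_{\Crit(f),\,P}$$
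as $F$-algebras.
\end{thm}
\begin{proof}
Let $R=\OO_{\Crit(f),P}$. By Proposition~\ref{class} and
Lemma~\ref{gamma}~(iii), we can choose $\Gamma$ and a class $z\in
H_3(\Gamma,\zz)$ whose image in $H_3(G(R),\zz)$ is non-degenerate. Let
$M$ be the model for $z$ given by Proposition~\ref{model}. The
representation $\rho:\pi_1M\to\Gamma\subset G(R)$ has Zariski dense
reduction. We check the hypotheses of Proposition~\ref{criterion}.

The image of the local homomorphism $S\to R$ contains the adjoint traces
of all elements of $\Gamma$. By Lemma~\ref{gamma}~(ii) it contains
$R_0$. It also contains the inverses of the elements of
$R_0\setminus\m$, so it is all of $R$. This is (i). Hypothesis (ii)
follows from Propositions~\ref{rigid} and~\ref{model}. For (iii), take
the image of $[M]$ in $H_3(\pi_1M,\zz)$.
\end{proof}

\begin{thm}\label{classify}
Fix $G$ as above. For a complete local $\qbar$-algebra $C$, the
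following are equivalent.

(i) $C$ is the complete local ring of $X_G(M)_{\qbar}$ at the character
of a good representation into $G(\qbar)$, for some closed oriented
three-manifold $M$.

(ii) The same holds with $M$ a hyperbolic integral homology sphere and
the representation Zariski dense.

(iii) $C$ is the complete local ring of $\Crit(f)$ at a closed point,
for some regular function $f$ on a smooth variety over $\qbar$.
\end{thm}
\begin{proof}
The data in (iii) are defined over a number field, so (iii) implies (ii)
by Theorem~\ref{realize}. Clearly (ii) implies (i).

The implication from (i) to (iii) is known. By \cite{PTVV}, the derived
stack of $G$-local systems on a closed oriented three-manifold is
$(-1)$-shifted symplectic. Near a good representation it is
Deligne--Mumford, and its classical truncation is a gerbe over $X_G(M)$
for the finite centre of $G$. An \'etale chart is therefore a
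$(-1)$-shifted symplectic derived scheme whose truncation is \'etale
over $X_G(M)$. By \cite{BBJ}, the truncation of such a derived scheme,
over an algebraically closed field of characteristic zero, is Zariski
locally a critical locus.
\end{proof}

\subsubsection*{Murphy's law for the reduced variety}

\begin{cor}\label{reduced}
Let $Y$ be a reduced scheme of finite type over a number field $F$, and
let $P\in Y(F)$. There are a hyperbolic integral homology sphere $M$ and
a Zariski dense character $\chi\in X_G(M)(F)$ such that a Zariski
neighbourhood of $P$ in $Y$ is isomorphic to a Zariski neighbourhood of
$\chi$ in the reduction of $X_G(M)_F$, with $P$ corresponding to $\chi$.
\end{cor}
\begin{proof}
We may assume that $Y$ is a proper closed subscheme of $\mathbb A^n$,
defined by $g_1,\ldots,g_r$. Put $f=\sum c_jg_j^2$, with general
rational coefficients $c_j$. Then $Y\subset\Crit(f)$. By Bertini's
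theorem, $f$ has no critical point with value zero outside $Y$. In
characteristic zero, $f$ is locally constant on $\Crit(f)_{\rm red}$. So
$Y$ is open in $\Crit(f)_{\rm red}$. Now apply Theorem~\ref{realize},
divide both rings by their nilradicals, and extend the isomorphism to
open neighbourhoods.
\end{proof}

In particular, every irreducible variety over $\qbar$ is birational to a
component of the $SL_2$-character variety of a hyperbolic homology
sphere.

\subsubsection*{Local weights}

The Behrend function $\nu_X$ of a complex scheme $X$ depends only on the
local scheme structure. If $X=\Crit(f)$ in a smooth variety of dimension
$n$, then $\nu_X(P)=(-1)^n(1-e_P)$, where $e_P$ is the Euler
characteristic of the Milnor fibre of $f$ at $P$; see
\cite[Section~1.2]{Beh}.

\begin{cor}\label{weights}
For every integer $r\geq1$, there is a hyperbolic integral homology
sphere $M$ such that $X_G(M)$ has an isolated Zariski dense character
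with local ring $\qq[t]/(t^r)$. Every non-zero integer is the value of
the Behrend function of $X_G(M)$ at a Zariski dense character, for some
hyperbolic integral homology sphere $M$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{realize} to $f=t^{r+1}$. On $\mathbb A^1$ this gives
the first statement and the value $r$. Regarding $f$ as a function on
$\mathbb A^2$ gives the value $-r$.
\end{proof}

\begin{rmk}
The construction gives no bound on the complexity of $M$. It also says
nothing about $X_G(M)$ away from a neighbourhood of $\chi$, and $\chi$
bears no prescribed relation to the holonomy of the hyperbolic
structure.
\end{rmk}

\end{document}
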